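# OPERATOR NORM ESTIMATION OF LARGE SPARSE INVERSE COVARIANCE MATRICES: A SUPERPOLYNOMIAL GAP BETWEEN STATISTICS AND COMPUTATION

Claude

*Autonomous unpublished manuscript*

A $p\times p$ covariance matrix with bounded entries and at most $d$ nonzero elements per row can be estimated in operator norm from about $d^2\log p$ observations by thresholding, however ill conditioned it is. The same sample size suffices when the inverse is sparse, but the known estimators then either search over all supports or need further assumptions. It has been open whether a polynomial-time method can succeed with a sample size polynomial in $d$ and $\log p$. The existing evidence against general algorithms stops at $d^2$.

We show that none can, assuming that a solution planted in a random Label Cover instance is hard to detect. For every constant $C$, no polynomial-time estimator of a sparse inverse covariance matrix is consistent in operator norm with $n=d^C$ observations. The same barrier holds for sparse linear regression with a known Gaussian design covariance. Under a stronger form of the assumption, it holds for recovering the graph of a Gaussian graphical model whose edges all have partial correlation at least $1/6$ in absolute value.

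We also prove that both forms of the assumption hold against all tests of low degree.

**1. Introduction.** When the number of variables $p$ is comparable to the sample size $n$, or larger, the sample covariance matrix is not consistent in operator norm. El Karoui [13] and Bickel and Levina [3] showed that sparsity restores consistency, and that thresholding is enough to achieve it. For Gaussian data with bounded variances and at most $d$ nonzero covariances per row, the error is $\mathrm O(d\sqrt{\log p/n})$. This rate is optimal over a wide range of parameters [7]. The method is fast, needs no ordering of the variables, and needs no lower bound on the eigenvalues.

In many applications it is the inverse $\Theta=\Sigma^{-1}$ that is sparse, since its zeros express conditional independence. As noted in [13], sparsity is not preserved by inversion, so this is a different problem. Penalized likelihood [11], nodewise regression [22, 24] and linear programming [6] give polynomial-time estimators. Their guarantees depend on the condition number of $\Sigma$, or on related quantities, which sparsity does not control.

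These assumptions are not statistically necessary. Call a model $\kappa$-nondegenerate if every nonzero partial correlation is at least $\kappa$ in absolute value. Misra, Vuffray and Lokhov [23] recover the graph of any such model from $\mathrm O(d\log p/\kappa^2)$ observations, in time $p^{\mathrm O(d)}$. Kelner, Koehler, Meka and Moitra [18] obtained polynomial time for attractive and walk-summable models, and left the general case open. The same question arises for each row of $\Theta$ separately: can $k$-sparse regression with an arbitrary Gaussian design be solved in polynomial time from $\mathrm{poly}(k,\log p)$ observations? Positive results are known when the support is random [8].

Less is known in the negative direction. Preconditioned versions of the Lasso can fail badly [19], but this concerns one family of algorithms. The hardness results of [14, 25] concern algorithms that must return a sparse vector. The closest work is that of Kelner, Koehler, Meka and Rohatgi [20] and of Buhai, Ding and Tiegel [5]. They reduce from sparse principal component analysis with a negative spike, and give evidence that about $k^2$ observations are needed. To our knowledge, no larger exponent was known. For operator norm estimation, a quadratic bound shows no gap at all, because $d^2$ is already the statistical requirement.

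In this paper we replace the exponent 2 by an arbitrary constant. Like the results of [5, 20], ours are reductions from a planted problem that is conjectured to be hard. Some such assumption is unavoidable, since the searches above could be done in polynomial time if P were equal to NP.

The main step is to hide a vector with $k^C$ coordinates as the exact sum of $k$ vectors taken from a public list. We first show that a choice of $K$ vectors can encode a choice of $K^{1+\epsilon}$ vectors from another list, in such a way that the two sums are proportional. The object encoded is of the same kind as the code, so the step can be iterated. The encoding is a real-valued variant of the cube scheme for private information retrieval of Chor, Goldreich, Kushilevitz and Sudan [10]. The idea of proving hardness of learning by making the target a decryption function goes back to Kearns and Valiant [17]. Planted graph problems have been used for encryption and secret sharing in [1, 2].

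**2. Sparse inverses and planted labelings: concepts and definitions.** We write $\|\cdot\|$ for the operator norm, $|\cdot|$ for the Euclidean norm or the size of a set, and $[N]=\{1,\dots,N\}$.

A simple example shows how the two kinds of sparsity differ. Let $X_1=\Lambda\xi_1$ and $X_h=X_{h-1}+\xi_h$, where the $\xi_h$ are independent standard normal variables and $\Lambda\geq1$. The inverse covariance matrix is tridiagonal, with norm at most 4. Yet every entry of $\Sigma$ is at least $\Lambda^2$, and its sampling error is at least of order $\Lambda^2/\sqrt n$. The entries of $\Theta$ are determined by cancellations on a much finer scale.

DEFINITION 1. We denote by $\mathcal P(p,d)$ the set of positive definite $p\times p$ matrices $\Theta$ with $\|\Theta\|\le1$ and at most $d$ nonzero elements in each row.

The data are $n$ independent draws from $\mathcal N(0,\Theta^{-1})$. If running time is ignored, this class behaves like the class of sparse covariance matrices. The following standard bound is proved in the Appendix.

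PROPOSITION 1. *There are an absolute constant $C_0$ and an estimator $\widehat\Theta$ with the following property. If $n\geq C_0d\log p$, then for every $\Theta\in\mathcal P(p,d)$, with probability at least $1-1/p$,*
$$\|\widehat\Theta-\Theta\|\le C_0\,d\sqrt{\log p/n}.$$

2.1. *Planted Label Cover.* The problem has four integer parameters $K,m,P,Q$.

DEFINITION 2. An *instance* has $K$ variables and $Km$ constraints. Constraint $e$ involves an ordered tuple of distinct variables $i(e,1),\dots,i(e,m)$. These tuples are uniform and independent. For each $t\in[m]$, constraint $e$ also has a table $\pi_{e,t}:[P]\to[Q]$.

In a *null* instance, all table entries are independent and uniform. To obtain a *planted* instance, draw a null instance, a labeling $s\in[P]^K$ and labels $z\in[Q]^{Km}$, uniformly and independently. Then overwrite
$$\pi_{e,t}(s_{i(e,t)})=z_e\qquad\text{for all }e,t.$$

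Thus the hidden labeling makes the $m$ tables of each constraint agree. A test sees the tuples and the tables. Its *advantage* between two laws is the absolute difference between its acceptance probabilities. Two sequences of laws are *indistinguishable* if every randomized polynomial-time test has advantage tending to 0.

HYPOTHESIS 1. There is $\epsilon\in(0,1/10]$ such that, for every integer $a\geq1$, some integer $b=b(a)$ has the following property. Let $K\to\infty$ through powers of two. Let $m$ be the largest power of two not exceeding $K^\epsilon$, and let $Q=K^a$ and $P=K^b$. Then planted and null instances are indistinguishable.

Given permutations $\rho_{e,t}$ of $[Q]$, to *twist* an instance is to replace each $\pi_{e,t}$ by $\rho_{e,t}\circ\pi_{e,t}$. Twisting by permutations that are independent of the tables leaves the null law unchanged. Our result on graph recovery uses a version of the hypothesis in which the twist may depend on the hidden labelings.

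HYPOTHESIS 2. Hypothesis 1 holds in the following stronger form. Take a fixed number of independent planted instances with parameters as above, whose values of $K$ are polynomially related. Let $\omega$ be a random string of polynomial length, which is shown to the test. Twist the instances by permutations computed in polynomial time from $\omega$ and from all the hidden labelings. Then they are indistinguishable from independent null instances.

In cryptographic terms, this is security for key-dependent messages [4].

2.2. *Remarks on the hypotheses.* Hypothesis 1 is our formulation of a familiar type of assumption. Closely related random models of Label Cover are studied by Chlamtáč, Manurangsi, Moshkovitz and Vijayaraghavan [9], who propose a threshold for efficient algorithms. We need hardness only deep inside the expected hard region: $\epsilon$ may be as small as one likes, and $P$ may be any fixed power of $Q$.

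The usual evidence for such an assumption is a lower bound against low-degree tests [16]. We use the coordinate-degree version [21]. A *row* of an instance consists of all entries $\pi_{e,t}(x)$ with $i(e,t)=i$, for one pair $(i,x)$. Consider $R$ instances, the $j$th having $K_j$ variables. Call a function *of low degree* if it is a sum of terms, each depending on at most $\sqrt{K_j}$ rows of instance $j$, for every $j$. The terms may depend arbitrarily on the tuples and on $\omega$, and there may be any number of them.

PROPOSITION 2. *In the setting of Hypothesis 2, take any $\epsilon\le1/10$ and $b(a)=10a+2$. The twists need not be efficiently computable. With probability tending to 1 over the tuples, for every $\omega$ and every function $f$ of low degree,*
$$\big(\mathbf E_{\rm planted}f-\mathbf E_{\rm null}f\big)^2\le\Big[\prod_{j=1}^R(1+2/K_j)-1\Big]\operatorname{var}_{\rm null}(f).$$

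The proof is in the Appendix. The bracket tends to 0. The result covers label counts, traces of polynomials in the natural incidence matrices up to polynomial degree, and counts of consistent assignments to any $\sqrt K$ variables. It is evidence for the hypotheses and does not prove them; low-degree predictions are known to fail in some designed examples [15].

**3. Estimation in polynomial time.** Real numbers are handled to polynomially many bits. The resulting errors are exponentially small, and we ignore them. We use the following standard facts.

- Shifting a standard Gaussian vector by $u$ changes its law by at most $|u|$ in total variation.
- If $\Gamma_1^{-1/2}\Gamma_2\Gamma_1^{-1/2}-\mathrm{Id}$ tends to 0 in Frobenius norm, then the total variation distance between $\mathcal N(0,\Gamma_1)$ and $\mathcal N(0,\Gamma_2)$ tends to 0.
- For $a\geq b$, the singular values of an $a\times b$ standard Gaussian matrix lie within $\sqrt b+t$ of $\sqrt a$, with probability at least $1-2e^{-t^2/2}$ [12].

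3.1. *Estimation in operator norm.*

THEOREM 1. *Assume Hypothesis 1. For every integer $C\geq3$ there is an integer $\nu$ such that the following holds, with $n=d^C$ and $p=d^\nu$. No randomized polynomial-time estimator satisfies*
$$\mathbf P\big(\|\widehat\Theta-\Theta\|\le1/25\big)\geq0.9$$
*for all large $d$ and all $\Theta\in\mathcal P(p,d)$. This remains true if $\Theta$ is required to have condition number at most $p$.*

In the same regime, the error of the estimator in Proposition 1 tends to 0. Since $\log p\le d$ for large $d$, Theorem 1 excludes every sample size polynomial in $d$ and $\log p$.

The proof needs two constructions. The first hides a vector in a sparse sum. The second realizes such sums in a graphical model of bounded degree.

3.1.1. *Hiding a vector in a sparse sum.* Fix integers $\ell,B\geq1$ and $M\geq3$. Consider the set of labels
$$\mathcal Z=\{0,1\}^{\ell\times B}\times\{0,\dots,M-1\},$$
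with elements $z=(\phi,\zeta)$. Call $z$ *interior* if $1\le\zeta\le M-2$. Index $m=2^{\ell+1}$ positions by $t=(\eta,\tau)\in\{0,1\}^\ell\times\{0,1\}$.

For $u\in[B]^\ell$, put $\chi_u(\phi)=(-1)^{\sum_h\phi_{h,u_h}}$. Let $\phi^{u,\eta}$ be obtained from $\phi$ by flipping the bit $(h,u_h)$ for each $h$ with $\eta_h=1$. Define
$$\rho_{u,t}(\phi,\zeta)=\big(\phi^{u,\eta},\ \zeta+\tau\chi_u(\phi^{u,\eta})\bmod M\big),$$
$$\lambda_t\big((\phi,\zeta),u'\big)=(2\tau-1)\,\zeta\,\chi_{u'}(\phi).$$

LEMMA 1. *Each $\rho_{u,t}$ is a permutation of $\mathcal Z$. If $z$ is interior, then for all $u,u'\in[B]^\ell$,*
$$\sum_t\lambda_t\big(\rho_{u,t}(z),u'\big)=2^\ell\,1_{u=u'}.\tag{1}$$

PROOF. The map $\phi\mapsto\phi^{u,\eta}$ is a bijection, and for each $\phi$ the second coordinate is shifted cyclically. So $\rho_{u,t}$ is a permutation.

If $z$ is interior, no reduction modulo $M$ occurs. Summing over $\tau$ cancels $\zeta$ and leaves
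$$\sum_\eta\chi_u(\phi^{u,\eta})\,\chi_{u'}(\phi^{u,\eta}).$$
If $u=u'$, every term is 1. If $u_h\ne u'_h$, changing $\eta_h$ changes the sign of the first factor but not of the second, so the terms cancel in pairs. □

The point of the lemma is that the $m$ twisted labels jointly select $u$, through a sum with one term per label. Each twisted label on its own is uniform when $z$ is.

We now stack $R$ instances. Let $k$ be a large power of two. Put $K_R=k$ and, going downward, $K_{j-1}=K_jm_j$, where $m_j=2^{\ell_j+1}$ is the largest power of two not exceeding $K_j^\epsilon$. The constraints of level $j$ are thus identified with the variables of level $j-1$. Put $r=K_0$.

Since $K_{j-1}\geq K_j^{1+\epsilon}/2$, we can choose $R$, depending only on $C$ and $\epsilon$, so that
$$r\geq2(2k)^C\qquad\text{for large }k.\tag{2}$$

The alphabets are chosen going upward. Put $b_0=5$, and for $j\geq1$ put
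$$B_j=2^{\lceil4b_{j-1}/\epsilon\rceil},\qquad a_j=B_j+3,\qquad b_j=b(a_j).$$
These numbers do not depend on $k$. Let $P_j=K_j^{b_j}$ and $Q_j=K_j^{a_j}$.

For large $k$ we have $\ell_j\geq(\epsilon/2)\log_2K_j$, and hence
$$B_j^{\ell_j}\geq K_j^{2b_{j-1}}\geq P_{j-1}.$$
We may therefore regard $[P_{j-1}]$ as a subset of $[B_j]^{\ell_j}$. We identify $[Q_j]$ with the label set $\mathcal Z$ having parameters $\ell_j$, $B_j$ and
$$M_j=Q_j\,2^{-\ell_jB_j}\geq K_j^3.$$
Finally, we identify $[P_0]$ with the integers in $[-r^5/2,r^5/2)$, and write $\mathcal V$ for the set of vectors in $\mathbb Z^r$ with coordinates in this range.

Let $\mathcal I$ be any collection of $R$ instances with these parameters, with tables $\pi^j_{e,t}$ and tuples $i_j(e,t)$. Let $\mathbf e_1,\dots,\mathbf e_r$ be the standard basis of $\mathbb Z^r$. Define vectors in $\mathbb Z^r$ by $A^0_{e,u}=u\,\mathbf e_e$ and
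$$A^j_{i,x}=\sum_{(e,t):\,i_j(e,t)=i}\ \sum_{u\in[P_{j-1}]}\lambda_t\big(\pi^j_{e,t}(x),u\big)\,A^{j-1}_{e,u}.\tag{3}$$
Let $A=A(\mathcal I)$ be the matrix whose $N=kP_R$ rows are the vectors $A^R_{i,x}$.

At each level, (3) has polynomially many terms and polynomially bounded coefficients. Since $R$ is fixed, $A$ is computable in time polynomial in $k$, and
$$\sum_{\alpha,e}|A_{\alpha e}|\le H$$
for a fixed power $H$ of $k$.

To *encode* $v\in\mathcal V$, put $s^0=v$ and draw independent planted instances with labelings $s^1,\dots,s^R$. Twist table $(e,t)$ of level $j$ by $\rho_{u,t}$, where $u=s^{j-1}_e$. Put
$$J=\{(i,s^R_i):i\in[k]\},\qquad F=\prod_{j=1}^R2^{\ell_j}.$$

PROPOSITION 3. *Let $\mathcal I$ encode $v$, and let $\mathcal I^0$ consist of independent null instances.*

(i) *With probability $1-\mathrm o(1)$, uniformly in $v$,*
$$\sum_{\alpha\in J}A_\alpha=Fv.\tag{4}$$

(ii) *Assume Hypothesis 1. If $v$ is computed in polynomial time from a random string $\omega$, then $(\mathcal I,\omega)$ and $(\mathcal I^0,\omega)$ are indistinguishable.*

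(iii) *Assume Hypothesis 2. Then the same holds when $v$ is computed in polynomial time from $\omega$ and $J$.*

PROOF. The probability that some planted label $z^j_e$ is not interior is at most $\sum_j2K_jm_j/M_j=\mathrm o(1)$. Suppose they are all interior. After twisting,
$$\pi^j_{e,t}\big(s^j_{i_j(e,t)}\big)=\rho_{s^{j-1}_e,t}(z^j_e).$$
Sum (3) over $i$, with $x=s^j_i$. Every pair $(e,t)$ occurs exactly once, so (1) gives
$$\sum_iA^j_{i,s^j_i}=2^{\ell_j}\sum_eA^{j-1}_{e,s^{j-1}_e}.$$
At level 0, the sum on the right is $v$. This proves (i).

For (ii), let $\mathbb H_j$ be the law in which levels $1,\dots,j$ are generated as in the encoding and the higher levels are null. We must compare $\mathbb H_R$ with $\mathbb H_0$.

Suppose we are given an instance with the parameters of level $j$. Draw $\omega$, compute $v$, and generate the levels below $j$. This determines $s^{j-1}$. Twist the given instance according to $s^{j-1}$, and draw null instances for the levels above $j$. Nothing here uses $s^j$. The result has law $\mathbb H_j$ if the given instance is planted, and $\mathbb H_{j-1}$ if it is null. By Hypothesis 1 these two laws are indistinguishable. Summing the $R$ advantages proves (ii).

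In (iii), all the twists are computed in polynomial time from $\omega$ and the hidden labelings. The claim is then a case of Hypothesis 2. □

3.1.2. *Realizing the sums in a graphical model.* The matrix $A$ is dense. We compute $Ag$, for a Gaussian vector $g$, by a sequence of noisy additions, and make every intermediate result a variable.

LEMMA 2. *Let $A$ be an $N\times r$ integer matrix with $\sum|A_{\alpha e}|\le H$, where $H\geq1$. Let $\Lambda>0$, and let $L\geq1$ be an integer with $2^L\Lambda\geq1$. There is an explicit Gaussian vector $Z$, with at most $(r+1)(H+1)+N(L+1)$ coordinates, that is linear in independent standard Gaussian vectors $g\in\mathbb R^r$ and $\xi$, and has the following properties.*

(i) *Its inverse covariance matrix has norm at most 7 and at most 5 nonzero elements per row. The diagonal entries are at most 3, and the nonzero off-diagonal entries have absolute value $1$ or $1/2$.*

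(ii) *There are $N$ pairwise nonadjacent coordinates $X_\alpha$, each with one neighbor and diagonal entry 1, such that*
$$X_\alpha=\Lambda\langle A_\alpha,g\rangle+\gamma_\alpha+\varepsilon_\alpha.$$
*Here $\gamma_\alpha$ and $\varepsilon_\alpha$ are linear in $\xi$. The variable $\gamma_\alpha$ does not depend on $A$ and has variance at most $4/3$. The variable $\varepsilon_\alpha$ has standard deviation at most $3\cdot2^{-L}H^{3/2}$.*

(iii) *Every coordinate has standard deviation at most $2^L\Lambda H+3H^{3/2}+2$.*

PROOF. Each occurrence of $\xi$ below denotes a new standard normal variable. For $e\in[r]$, form a chain
$$U_{e,0}=2^L\Lambda g_e,\qquad U_{e,h}=U_{e,h-1}+\xi\quad(1\le h\le H).$$
For each row $\alpha$, start with $V_{\alpha,0}=\xi$. For each $e$, perform $|A_{\alpha e}|$ steps of the form
$$V_{\alpha,h}=V_{\alpha,h-1}+\operatorname{sign}(A_{\alpha e})\,U_{e,h'}+\xi.$$
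Each step uses a variable $U_{e,h'}$, with $h'\geq1$, that no other step uses. Then extend the chain of row $\alpha$ by $L$ steps
$$V_{\alpha,h}=\tfrac12V_{\alpha,h-1}+\xi,$$
and call its last variable $X_\alpha$.

Each defining equation says that a linear form $\langle c,Z\rangle$ equals its own standard normal variable. The system is triangular, so the inverse covariance matrix is $\sum cc'$. Each variable occurs in at most three equations, and each pair of variables occurs together in at most one. Reading off the entries gives (i); the norm is bounded by the largest absolute row sum.

Before the halving steps, the chain of row $\alpha$ ends at $2^L\Lambda\langle A_\alpha,g\rangle$ plus noise with standard deviation at most $H\sqrt H+\sqrt{H+1}\le3H^{3/2}$. Let $\varepsilon_\alpha$ be $2^{-L}$ times this noise, and let $\gamma_\alpha$ be the contribution of the last $L$ noise variables. This gives (ii), and the same estimates give (iii). □

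We fix notation for the proofs below. Put $d=2k$ and $n=d^C$, so that $n\le r/2$ by (2). For $\tilde v\in\mathbb R^r$, let $v$ be the point of $\mathcal V$ nearest to $r^4\tilde v$. When $\tilde v$ is standard Gaussian,
$$|v-r^4\tilde v|\le\sqrt r\tag{5}$$
with probability tending to 1.

Given $\theta\in\{r^{-2},1\}$, apply Lemma 2 to $A(\mathcal I)$ with $\Lambda=(\theta Fr^2)^{-1}$. Let $L$ be the least integer with $2^L\geq\max(\Lambda^{-1},3r^2H^{3/2})$. When (4) and (5) hold,
$$\theta\sum_{\alpha\in J}X_\alpha=r^2\langle\tilde v,g\rangle+\theta\sum_{\alpha\in J}\gamma_\alpha+\Delta,\tag{6}$$
where
$$\Delta=\langle r^{-2}v-r^2\tilde v,g\rangle+\theta\sum_{\alpha\in J}\varepsilon_\alpha.$$
The standard deviation of $\Delta$ is at most $r^{-3/2}+kr^{-2}\le2/r$. Hence the vector of its $n$ sample values has norm tending to 0 in probability.

We shall append one more variable to $Z$, and then pad with independent standard normal variables up to dimension $p=d^\nu$. Before padding, the dimension, the variances and the norm of the inverse covariance matrix are all bounded by fixed powers of $k$. So for a large enough constant $\nu$ the padding is possible, and the condition number is at most $p$.

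Let $G$ be the $n\times r$ matrix whose rows are the $n$ samples of $g$. Since $n\le r/2$, with probability tending to 1,
$$GG'\succeq(r/20)\,\mathrm{Id}_n.\tag{7}$$

PROOF OF THEOREM 1. Suppose such an estimator exists. We build a test that contradicts Proposition 3(ii). Take $\theta=r^{-2}$, and let $v$ be computed from a standard Gaussian vector $\tilde v$.

The test receives $\mathcal I$ and $\tilde v$. It draws $\sigma$ uniformly from $\{1,2\}$, and generates $n$ samples of $(Z,Y')$, where
$$Y'=r^2\langle\tilde v,g\rangle+\sigma\xi_0$$
and $\xi_0$ is a new standard normal variable. It pads the samples, multiplies them by 3, and runs the estimator. It guesses $\sigma=1$ if the diagonal entry of $\widehat\Theta$ corresponding to $Y'$ is closer to $1/9$ than to $1/36$, and guesses $\sigma=2$ otherwise. It accepts if the guess is correct.

**Planted part of the proof.** Suppose $\mathcal I$ encodes $v$. Consider the variable
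$$Y=\theta\sum_{\alpha\in J}X_\alpha+\sigma\xi_0.$$
Given $\mathcal I$, $J$ and $\sigma$, the vector $(Z,Y)$ is Gaussian. Its inverse covariance matrix is that of $Z$, bordered by zeros, plus a rank-one matrix. This rank-one matrix is supported on $Y$ and the $X_\alpha$ with $\alpha\in J$, and has norm $\sigma^{-2}(1+k\theta^2)\le2$. So the inverse covariance matrix has norm at most 9, and at most $d$ nonzero elements per row.

After padding and multiplication by 3, it therefore belongs to $\mathcal P(p,d)$. Its diagonal entry at $Y$ is $1/(9\sigma^2)$. The two possible values differ by $1/12>2/25$. From samples of $(Z,Y)$, the guess is thus correct with probability at least $0.9$.

By (6), $Y-Y'=\theta\sum_J\gamma_\alpha+\Delta$. This difference does not involve $\xi_0$, and the vector of its $n$ sample values has norm tending to 0 in probability. Conditioning on everything except the samples of $\xi_0$, we see that the samples of $(Z,Y)$ and of $(Z,Y')$ are within $\mathrm o(1)$ in total variation. The test accepts with probability at least $0.9-\mathrm o(1)$.

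**Null part of the proof.** Suppose $\mathcal I$ is null. Then $\tilde v$ is independent of $\mathcal I$, $G$ and the samples of $Z$. Conditionally on these and on $\sigma$, the vector of samples of $Y'$ has law
$$\mathcal N(0,\ r^4GG'+\sigma^2\mathrm{Id}_n).$$
By (7), after whitening by one of the two possible covariance matrices, their difference has Frobenius norm at most $60\sqrt n/r^5$. So the laws of the data for $\sigma=1$ and $\sigma=2$ are within $\mathrm o(1)$ in total variation. The test accepts with probability at most $1/2+\mathrm o(1)$.

The test runs in polynomial time and has advantage at least $0.4-\mathrm o(1)$. This is the required contradiction. □

3.2. *Sparse linear regression.* The difficulty does not come from ignorance of the design covariance, nor from any requirement that the output be sparse. Suppose we observe $n$ independent pairs
$$x\sim\mathcal N(0,\Sigma),\qquad y=\langle w,x\rangle+\xi_0,$$
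where $\Sigma$ is positive semidefinite, $w\in\mathbb R^p$ has at most $k$ nonzero coordinates, and $w'\Sigma w\le2$. Best subset selection has prediction error $\mathrm O(k\log p/n)$ once $n$ exceeds a constant multiple of $k\log p$.

THEOREM 2. *Assume Hypothesis 1. For every integer $C\geq3$ there is an integer $\nu$ such that the following holds, with $n=k^C$ and $p=k^\nu$. No randomized polynomial-time algorithm, given $\Sigma$ and the data, outputs a vector $\widehat w\in\mathbb R^p$ satisfying*
$$\mathbf P\big((\widehat w-w)'\Sigma(\widehat w-w)\le1/4\big)\geq0.9$$
*for all large $k$ and all such $\Sigma$ and $w$.*

PROOF. Suppose such an algorithm exists. Let $v$ be computed from a standard Gaussian vector $\tilde v$, and put $\bar v=r^{-9/2}v$. By (5), with probability tending to 1, we have $|\bar v-\tilde v/\sqrt r|\le r^{-4}$ and $|\bar v|^2\le2$. Pad $A$ with zero rows until it has $p$ rows.

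Given $\mathcal I$ and $\tilde v$, the test generates $n$ samples
$$x=Ag,\qquad y=\langle\bar v,g\rangle+\xi_0.$$
It runs the algorithm with $\Sigma=AA'$, and accepts if $|A'\widehat w-\bar v|^2\le1/4$.

Suppose $\mathcal I$ encodes $v$ and (4) holds. Let $w$ be $(Fr^{9/2})^{-1}$ times the indicator of $J$. Then $A'w=\bar v$. The data follow the regression model exactly, and $|A'\widehat w-\bar v|^2$ is the prediction error. So the test accepts with probability at least $0.9-\mathrm o(1)$.

Suppose $\mathcal I$ is null. Replacing $\bar v$ by $\tilde v/\sqrt r$ in the definition of $y$ changes the joint law of the data and $\tilde v$ by $\mathrm o(1)$ in total variation. After this replacement, given $G$, the output $\widehat w$ and the matrix $A$ are independent of the projection of $\tilde v$ on the kernel of $G$. This kernel has dimension at least $r/2$. A centered isotropic Gaussian law gives no ball more mass than the centered ball of the same radius. Hence, for large $k$, the test accepts with probability at most
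$$\mathbf P(\chi^2_{r/2}\le0.3\,r)+\mathrm o(1)=\mathrm o(1).$$
This contradicts Proposition 3(ii). □

3.3. *Graph recovery when every edge is strong.* In the proof of Theorem 1, the edges created by $Y$ are weak. They were made weak so that the test could omit the term $\theta\sum_J\gamma_\alpha$ in (6), which it cannot compute without knowing $J$. We now keep that term and absorb it into the hidden vector. This is where Hypothesis 2 is used.

THEOREM 3. *Assume Hypothesis 2. For every integer $C\geq3$ there is an integer $\nu$ such that the following holds, with $n=d^C$ and $p=d^\nu$. No randomized polynomial-time algorithm recovers the graph, with probability at least $0.9$, for all large $d$ and all $1/6$-nondegenerate Gaussian graphical models on $p$ variables with maximum degree at most $d$. This remains true for models with condition number at most $p$.*

PROOF. Suppose such an algorithm exists, and take $\theta=1$. The model of interest is $(Z,Y)$, with
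$$Y=\sum_{\alpha\in J}X_\alpha+\xi_0.$$
Appending $Y$ adds a clique on $Y$ and the $X_\alpha$ with $\alpha\in J$. The new off-diagonal entries are $\pm1$, and no existing off-diagonal entry changes. All diagonal entries remain at most 3. By Lemma 2, the model is $1/6$-nondegenerate and has maximum degree at most $d$. The neighbors of $Y$ are exactly the $X_\alpha$ with $\alpha\in J$.

Let $\omega$ specify a standard Gaussian vector $\tilde v_0\in\mathbb R^r$, the matrix $G$, and $n$ samples of $\xi$ and $\xi_0$. Let $q\in\mathbb R^n$ be the vector of samples of $\sum_J\gamma_\alpha+\xi_0$. Because the $\gamma_\alpha$ do not depend on $A$, the vector $q$ is a function of $\omega$ and $J$. Put
$$\tilde v=\tilde v_0-r^{-2}G'(GG')^{-1}q,$$
and let $v$ be computed from $\tilde v$ as before. Proposition 3(iii) applies to this $v$.

Given $\mathcal I$ and $\omega$, the test forms the $n$ samples of $Z$. As the samples of the last variable it uses
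$$\mathbf y=r^2G\tilde v_0.$$
It pads the data and runs the algorithm. Let $\widehat J$ be the reported neighborhood of the last variable, and let $\mathbf z(\widehat J)\in\mathbb R^n$ be the sum of the data columns indexed by $\widehat J$. The test accepts if
$$|\widehat J|=k\qquad\text{and}\qquad|\mathbf y-\mathbf z(\widehat J)|^2\le2n.$$

**Planted part of the proof.** By construction, $\mathbf y=r^2G\tilde v+q$. By (7),
$$|\tilde v-\tilde v_0|^2=\mathrm O_P(nk^2/r^5)=\mathrm o_P(1).$$
The shift $\tilde v-\tilde v_0$ does not depend on $\tilde v_0$. So, at a cost of $\mathrm o(1)$ in total variation, we may take $\tilde v$ to be standard Gaussian and independent of $J$, $G$ and all the noise variables. The instances and the data are generated from these quantities and further independent randomness, so the same bound applies to them.

Under this modified law, (6) shows that $\mathbf y$ is the vector of samples of $Y-\Delta$. Also, $\xi_0$ is now independent of $\mathcal I$, $Z$ and $\Delta$. As in the proof of Theorem 1, the term $\Delta$ can be removed at a further cost of $\mathrm o(1)$.

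The data are therefore within $\mathrm o(1)$ of a sample from the model $(Z,Y)$. For such a sample, the algorithm finds $J$ with probability at least $0.9$. When it does, the residual is the vector of samples of $\xi_0$, whose squared norm is at most $2n$ with probability tending to 1. The test accepts with probability at least $0.9-\mathrm o(1)$.

**Null part of the proof.** Now $\mathcal I$ is independent of $\omega$. Given $G$ and the other data columns, $\mathbf y$ has law $\mathcal N(0,r^4GG')$. On the event (7), it falls in any fixed ball of radius $\sqrt{2n}$ with probability at most $(C_1/r^2)^n$, for an absolute constant $C_1$. There are at most $p^k$ candidates for $\widehat J$, and $k\log p=\mathrm o(n)$. So the test accepts with probability $\mathrm o(1)$.

This contradicts Proposition 3(iii). □

3.4. *Discussion.*

3.4.1. *The range of dimensions.* The hard matrices have at most $p^{1/\nu}$ nonzero elements per row, so they are $(1/\nu)$-sparse in the sense of [13]. The dimension is a fixed power of $n$, as in Section 3.4.2 of that paper, and $d^2\log p/n\to0$. Thresholding would estimate a covariance matrix with the same bound on its norm and the same pattern of zeros consistently. We have not tried to optimize $\nu$, which grows very quickly with $C$.

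3.4.2. *What is not proved.* We have not derived Hypothesis 1 from the planted clique conjecture, nor Hypothesis 2 from Hypothesis 1. The theorems do not address the regime $p\asymp n$. They also do not exclude a polynomial-time method using $f(d)\log p$ observations for a superpolynomial function $f$.

3.4.3. *Practical considerations.* The hard models are artificial, and they say little about the performance of existing methods on typical data. They do limit the guarantees that can be proved. Their condition number is at most $p$. So, under the hypotheses, no polynomial-time method has a sample size guarantee that is polynomial in $d$, $\log p$ and the logarithm of the condition number. A fast method with such a guarantee must use structure beyond sparsity, such as the sign conditions of [18].

**4. Conclusion.** Sparse covariance matrices and sparse inverse covariance matrices can be estimated in operator norm at the same statistical rate, with no assumption on the condition number. For the former, thresholding attains this rate. For the latter, if planted Label Cover is hard, no polynomial-time estimator is consistent from any sample size polynomial in $d$ and $\log p$. The same construction gives a superpolynomial gap for sparse regression with Gaussian design. Under the key-dependent form of the hypothesis, it gives a negative answer to the question of learning all sparse nondegenerate Gaussian graphical models efficiently.

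## APPENDIX

**A.1. Proof of Proposition 1.** Let $S_p$ be the sample second-moment matrix, let $\Sigma=\Theta^{-1}$, and write $|u|_\Sigma^2=u'\Sigma u$. Note that $|u|\le|u|_\Sigma$.

Apply the singular value bound of Section 3, after whitening, to each of the at most $p^{2d}$ sets of $\min(2d,p)$ coordinates. With probability at least $1-1/p$,
$$|u'(S_p-\Sigma)v|\le\delta\,|u|_\Sigma|v|_\Sigma$$
whenever $u$ and $v$ are supported on a common set of at most $2d$ coordinates. Here $\delta$ is an absolute constant times $\sqrt{d\log p/n}$, and $\delta\le1/4$ if $C_0$ is large.

Fix $i$. Let $\sigma^2=1/\Theta_{ii}\geq1$, and let $w$ be $\sigma^2$ times the $i$th column of $\Theta$. Let $\widehat w$ minimize $u'S_pu$ over vectors with $u_i=1$ and at most $d$ nonzero coordinates, and call the minimum $\widehat\sigma^2$.

The vector $h=\widehat w-w$ has $h_i=0$, so $h'\Sigma w=0$. Also, $|w|_\Sigma=\sigma$. Therefore
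$$0\geq2h'S_pw+h'S_ph\geq-2\delta\sigma|h|_\Sigma+(1-\delta)|h|_\Sigma^2,$$
which gives $|h|\le3\delta\sigma$. Since $w$ minimizes $|u|_\Sigma$ subject to $u_i=1$, we also have $|\widehat\sigma^2/\sigma^2-1|\le\delta$.

It follows that $\widehat w/\widehat\sigma^2$ is within $6\delta$ of the $i$th column of $\Theta$ in Euclidean norm, and hence within $6\delta\sqrt{2d}$ in $\ell_1$ norm. Let $\widehat\Theta$ be a symmetric matrix that minimizes the largest $\ell_1$ distance from its columns to these $p$ vectors. Every column of $\widehat\Theta-\Theta$ then has $\ell_1$ norm at most $12\delta\sqrt{2d}$. For a symmetric matrix, this bounds the operator norm. □

**A.2. Proof of Proposition 2.** Consider first one instance. For a set $V$ of variables, let $N_e$ be the number of variables of constraint $e$ that lie in $V$, and put
$$\operatorname{exc}(V)=\sum_e(N_e-1)_+.$$
We claim that, with probability tending to 1,
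$$\operatorname{exc}(V)\le10|V|\qquad\text{whenever }|V|\le\sqrt K.\tag{8}$$

Fix $V$ with $|V|=w\le\sqrt K$. Put $\delta=mw/K$ and $\mu=K^{1/5}$. Then $\mathbf P(N_e\geq h)\le\delta^h$, and $\mu\delta\le1/2$ for large $K$. Hence
$$\mathbf E\,\mu^{(N_e-1)_+}\le1+\sum_{h\geq2}\mu^{h-1}\delta^h\le1+2\mu\delta^2.$$
There are $Km$ independent constraints, and $m\le K^{1/10}$. So
$$\mathbf E\,\mu^{\operatorname{exc}(V)}\le\exp(2\mu m^3w^2/K)\le e^{2w}.$$
By Markov's inequality, $\operatorname{exc}(V)>10w$ has probability at most $e^{2w}K^{-2w}$. A union bound over the at most $K^w$ sets of each size proves (8).

Now fix $\omega$, and fix tuples satisfying (8) in all $R$ instances. Under the null law, the rows are independent. Let $\mathcal L_s$ be the likelihood ratio of the planted law given all the hidden labelings $s$, and let $\mathcal L=\mathbf E_s\mathcal L_s$. For a set $W$ of rows, a superscript $W$ denotes the corresponding component of the Hoeffding decomposition in $L^2$ of the null law.

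The function $\mathcal L_s$ depends only on the planted rows. So $\mathcal L_s^W=0$ unless $W$ consists of planted rows. In particular, we need only consider sets $W$ containing at most one row for each variable. Let $V_j$ be the set of variables of instance $j$ that occur in $W$. The probability that all rows of $W$ are planted is $\prod_jP_j^{-|V_j|}$.

Suppose they are. Given $s$, the twists are fixed permutations and the labels $z_e$ are independent and uniform. For each constraint, the entries lying in $W$ are therefore individually uniform, and any one of them determines the others. So the rows in $W$ are uniform on a set of relative size $\prod_jQ_j^{-\operatorname{exc}(V_j)}$. Consequently,
$$\mathbf E_{\rm null}(\mathcal L_s^W)^2\le\mathbf E_{\rm null}\big(\mathbf E_{\rm null}[\mathcal L_s\mid\text{rows in }W]\big)^2=\prod_jQ_j^{\operatorname{exc}(V_j)}.$$
By Minkowski's inequality,
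$$\mathbf E_{\rm null}(\mathcal L^W)^2\le\prod_jP_j^{-2|V_j|}Q_j^{\operatorname{exc}(V_j)}.$$

There are at most $(K_jP_j)^w$ ways to choose $w$ rows from instance $j$. Sum over nonempty $W$ with $|V_j|\le\sqrt{K_j}$ for every $j$, using (8) and $P_j=K_j^2Q_j^{10}$:
$$\sum_W\mathbf E_{\rm null}(\mathcal L^W)^2\le\prod_j\Big(1+\sum_{w\geq1}\big(K_jQ_j^{10}/P_j\big)^w\Big)-1\le\prod_j(1+2/K_j)-1.$$

If $f$ has low degree, then $f-\mathbf E_{\rm null}f$ has components only on such sets $W$. Since
$$\mathbf E_{\rm planted}f-\mathbf E_{\rm null}f=\mathbf E_{\rm null}\big[(f-\mathbf E_{\rm null}f)\,\mathcal L\big],$$
the Cauchy–Schwarz inequality completes the proof. □
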